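\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\He}{He}
\newcommand{\R}{\mathbb R}

\title{Equivalence of Detection and Recovery in Tensor PCA and Sparse PCA: A Reduction Based on Gaussian Smoothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that detecting a spike and estimating it are computationally equivalent in tensor PCA of every order and in sparse PCA. In dimension $d$, any test with constant advantage at signal strength $\lambda$ can be converted into an estimator that recovers the spike, or its support in the sparse case, at strength $d^{\varepsilon}\lambda$. The conversion uses the test as a black box and has polynomial overhead for every fixed $\varepsilon>0$. With quasi-polynomial overhead the loss is polylogarithmic. For the spiked covariance model, the spike variance must stay below the noise variance. The reduction rests on a result for general priors in Gaussian noise: if a test beats a bound given by the first few cumulants of the prior, then a derivative of the smoothed test, corrected by a polynomial, estimates a nonconstant function of the signal with small relative error. Symmetry then turns this function into the spike. We also obtain the exact optimal advantage of efficient tests in two of the models, assuming only that recovery is hard, and we show that squared overlap slightly above $d^{-1/2}$ in tensor PCA can be boosted to $1-o(1)$.
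\end{abstract}

\section{Introduction}

Finding a rank-one signal in Gaussian noise is a basic task in high-dimensional statistics. In tensor PCA [Montanari and Richard (2014)] and sparse PCA [Johnstone and Lu (2009)], known polynomial-time methods can require a much stronger signal than exhaustive search. Evidence that this gap is intrinsic comes from reductions from planted clique and its variants [Berthet and Rigollet (2013); Brennan and Bresler (2020)], from sum-of-squares lower bounds [Hopkins et al.\ (2017)], and from low-degree polynomials [Kunisky et al.\ (2019); Wein (2025)]. Inside the gap, subexponential algorithms trade running time against signal strength [Wein et al.\ (2019); Ding et al.\ (2024)].

Each model poses two questions: whether a spike is present, and where it points. An estimator readily gives a test. The converse is not automatic, and for planted submatrices detection appears to be much easier than recovery [Schramm and Wein (2022)]. For tensor PCA and sparse PCA, the best known algorithms for the two tasks have the same threshold exponents. This leaves open whether a better test would also give a better estimator, and whether hardness of testing can be based on the weaker assumption that estimation is hard. Answering these questions requires a search-to-decision reduction.

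To state the problem, let $X\in\R^N$ be drawn from a known prior and let $W\sim N(0,I_N)$ be independent of it. A test of
\[
H_0:\ Y=W \qquad\text{versus}\qquad H_1:\ Y=X+W
\]
is a measurable function $F:\R^N\to[0,1]$, and its advantage is $\Adv(F)=|\E F(X+W)-\E F(W)|$. We are given access to $F$ and one observation $LX+W$, and we want to recover the spike with the loss factor $L$ as small as possible. There are two obstacles. First, the test returns one bit, which need not respond noticeably to any single coordinate of the spike. Second, the observation can be split into only $L^2$ independent copies of $X+W$. When $L$ is small, almost all queries to the test must therefore share their noise.

Reductions in the easy direction, from an estimator to a test, appear in Brennan et al.\ (2018, Section 10) and Brennan and Bresler (2020, Section 17.2). Bresler and Harbuzova (2026) relate tensor PCA to noisy $k$-XOR, for both detection and recovery. Search-to-decision reductions are known for planted clique [Alon et al.\ (2007); Hirahara and Shimizu (2024)] and for learning with errors [Regev (2009)]. They are also known, with a polynomial loss in sample size, for random local functions and sparse noisy parities [Applebaum (2013); Bogdanov et al.\ (2025)]. These arguments use the discrete structure of their problems. To our knowledge, no reduction with arbitrarily small polynomial loss was known for the models studied here.

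The closest work in technique is Nagda and Raghavendra (2025). They remove the low-degree part of a planted clique test and apply a noise operator, which turns a weak test into a stronger test. Nagda and Wein (2026) pass from weak to strong testing in the spiked Wigner model. We borrow the idea of subtracting a polynomial before smoothing, but we choose the polynomial under the alternative, and our output is an estimator. The polynomial is an Appell expansion, which centers successive derivatives. Repeated centering and cumulants play a similar role in the proof of the Kannan--Lov\'asz--Simonovits conjecture by Balasubramanian and Kasiviswanathan (2026), which Li and Zadik (2026) interpret in terms of estimation in Gaussian noise.

\subsection{Our contributions}

\begin{itemize}
\item We prove a reduction for every samplable prior satisfying a mild moment bound (Theorem~\ref{thm:general}). If a test beats an explicit cumulant bound, then a nonconstant function of $X$ can be estimated almost perfectly from a slightly stronger observation.

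\item We deduce that detection and recovery are equivalent in tensor PCA, sparse tensor PCA and the sparse spiked covariance model with a small spike (Theorem~\ref{thm:main}). The loss in signal strength is $d^\varepsilon$ with polynomial overhead, and polylogarithmic with quasi-polynomial overhead. No hardness conjecture is used.

\item For even-order tensor PCA and the sparse spiked Wigner model, we show that hardness of recovery makes a linear test optimal among all polynomial-time tests, including the leading constant (Theorem~\ref{thm:optimal}). For tensor PCA we also convert very weak estimators into consistent ones (Theorem~\ref{thm:weak}).
\end{itemize}

\subsection{Notations}

For vectors and tensors, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ are the entrywise Euclidean inner product and norm. We write $\nabla^jf$ for the tensor of $j$th partial derivatives of $f$. A prime on a random variable denotes an independent copy. Algorithms are randomized, use real arithmetic, and can draw Gaussian variables and compute leading eigenvectors. A call to $F$ at $y$ returns an independent bit with mean $F(y)$. Model parameters are known to the algorithm.

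\section{Background on Gaussian Smoothing and Cumulants}

Let $f:\R^N\to\R$ have polynomial growth, let $\sigma>0$, and put $h(z)=\E f(z+\sigma W)$. With $\He_i$ denoting the Hermite tensor of order $i$, Gaussian integration by parts and Parseval's identity give
\begin{equation}\label{eq:parseval}
\nabla^ih(z)=\sigma^{-i}\E[f(z+\sigma W)\He_i(W)],\qquad
\operatorname{Var}f(z+\sigma W)=\sum_{i\ge1}\frac{\sigma^{2i}}{i!}\|\nabla^ih(z)\|^2 .
\end{equation}
The power function of a test is $G(z)=\E F(z+W)$. Since $0\le F\le1$, for all $z$, all $i\ge1$ and all unit vectors $u$,
\begin{equation}\label{eq:bessel}
\|\nabla^iG(z)\|^2\le i!/4,\qquad |\langle u,\nabla G(z)\rangle|\le \E\langle u,W\rangle_+=1/\sqrt{2\pi}.
\end{equation}

Let $\mu_l=\E X^{\otimes l}$. The cumulant tensors of $X$ are
\begin{equation}\label{eq:cumulant}
\kappa_l=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{I\in\pi}\mu_{|I|},
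\end{equation}
where $\pi$ ranges over partitions of $\{1,\dots,l\}$ and each factor occupies the slots in its block $I$. We use the classical cumulant expansion [see Barbour (1986)]: for every polynomial $q$,
\begin{equation}\label{eq:expansion}
\E\langle X,\nabla q(tX)\rangle=\sum_{l\ge1}\frac{t^{l-1}}{(l-1)!}\langle\kappa_l,\E\nabla^lq(tX)\rangle .
\end{equation}
This follows by comparing coefficients in $\nabla\Psi=\Psi\,\nabla\log\Psi$, where $\Psi(z)=\E e^{\langle z,X\rangle}$ is read as a formal power series.

Finally, an observation can be weakened by rescaling it and adding noise. It can also be split: if $Y=\sqrt2X+W$, then
\begin{equation}\label{eq:split}
Y_\pm=(Y\pm W')/\sqrt2
\end{equation}
are two copies of $X+W$ that are independent given $X$.

\section{Methodology}\label{sec:method}

We first treat a general prior.

\begin{assumption}\label{ass:moment}
The prior can be sampled, and there is a known $\Lambda\ge1$ with $(\E\|X\|^p)^{1/p}\le p\Lambda/2$ for every even $p\ge2$.
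\end{assumption}

A first attempt is to estimate the vector field $\nabla G$ along the ray through the signal. Indeed, $\Adv(F)=|\int_0^1\E\langle X,\nabla G(tX)\rangle\,dt|$, so this field has a component along $X$ for some $t$. That component may be as small as $\Adv(F)/\Lambda$, whereas \eqref{eq:parseval} bounds the estimation error from $LX+W$ only by $O(1/L)$. This argument needs $L$ of order $\Lambda$, which is polynomially large in our applications.

We instead use derivatives of all orders up to some $J$. By \eqref{eq:parseval}, the error in estimating one derivative is governed by the higher ones, so we look for an order at which the derivatives stop growing quickly. Their means carry no information about $X$ but do contribute error, so we remove them first.

For $t\in[0,1]$, put $\beta_l(t)=\E\nabla^lG(tX)$. Let $q_t$ be the polynomial of degree at most $J$ with
\[
\E\nabla^lq_t(tX)=\beta_l(t),\qquad l=0,\dots,J .
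\]
It exists and is unique. Indeed, for $q_t(z)=\sum_l\langle c_l,z^{\otimes l}\rangle/l!$ with symmetric $c_l$, these conditions form the triangular system
\begin{equation}\label{eq:triangular}
c_l=\beta_l(t)-\sum_{i=1}^{J-l}\frac{t^i}{i!}\,c_{l+i}\cdot\mu_i,
\end{equation}
where the dot contracts $i$ indices. Define
\[
h_t=G-q_t,\qquad a_j(t)=\bigl(\E\|\nabla^jh_t(tX)\|^2/j!\bigr)^{1/2},\quad j\ge1 .
\]

Fix $r,\eta\in(0,1)$ and set $L=8\sqrt J/(\eta r)$. Consider the pairs $(t,j)$ in which $t\in[0,1]$ is a multiple of $r^J/\Lambda$ and $1\le j\le J$. Call such a pair \emph{near-maximal} if $r^ja_j(t)$ is at least half of its maximum over these pairs. For a near-maximal pair, put $\sigma=t/L$, let $\widetilde q$ be the polynomial with $\E\widetilde q(z+\sigma W)=q_t(z)$, and define
\[
f(y)=\E F\bigl(y+\sqrt{1-\sigma^2}\,W'\bigr)-\widetilde q(y),\qquad
T_0(Y)=(\nabla^jf)(\sigma Y),\qquad b(z)=(\nabla^jh_t)(tz).
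\]
The statistic $T_0(LX+W)$ is unbiased for $b(X)$ given $X$. The next theorem shows that it is accurate whenever the advantage exceeds
\[
\Delta_J=\frac{\|\kappa_1\|}{\sqrt{2\pi}}+\sum_{l=2}^J\frac{\|\kappa_l\|}{\sqrt{l!}}
\]
by a small margin.

\begin{theorem}[From a test to an estimator]\label{thm:general}
Suppose that Assumption~\ref{ass:moment} holds and $\Adv(F)>\Delta_J+3\Lambda r^J$. Let $Y=LX+W$ and $M=2N\Lambda L$.
\begin{enumerate}
\item For every near-maximal pair, $\E b(X)=0$, $\E\|b(X)\|^2\ge r^{2J}$, and
\[
\E\|T_0(Y)-b(X)\|^2\le\tfrac14\eta^2\E\|b(X)\|^2,\qquad
\E\|\nabla b(X)\|^2\le\eta^2L^2\E\|b(X)\|^2 .
\]
\item If $F$ and the prior are invariant under an orthogonal map $O$, then $b(Oz)=O^{\otimes j}b(z)$.
\item There is a procedure, independent of $Y$, that with probability at least $1-1/M$ selects a near-maximal pair and a randomized statistic $T$ with
\[
\E\|T(Y)-b(X)\|^2\le\eta^2\E\|b(X)\|^2 .
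\]
The procedure and $T$ use $M^{O(J)}$ operations, prior samples and calls to $F$.
\end{enumerate}
\end{theorem}

It remains to extract a spike $x\in\R^d$ from $T$. In our models, $T$ lies in a space $\mathcal H=(\R^d)^{\otimes K}\otimes\R^p$, and orthogonal maps of $\R^d$ act on its first $K$ factors. By part 2, the symmetries that fix $x$ nearly fix $T$. We locate $x$ by finding the symmetries that move $T$.

For a spherical prior, let $e_1,\dots,e_d$ be the standard basis and put $A_{v,i}=ve_i^\top-e_iv^\top$. Let $A_{v,i}\cdot U$ be the sum, over the $K$ slots, of $A_{v,i}$ applied to that slot of $U\in\mathcal H$. Define
\[
Q_U(v)=\Bigl(\sum_{i=1}^d\|A_{v,i}\cdot U\|^2\Bigr)^{1/2},\qquad
\widehat x\in\arg\max_{\|v\|=1}Q_T(v).
\]
Since $Q_T^2$ is a quadratic form, $\widehat x$ is a leading eigenvector of a $d\times d$ matrix.

For an $s$-sparse prior, let $\tau_{il}$ exchange coordinates $i$ and $l$, and define
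\[
Z_i(U)=\Bigl(\frac1d\sum_{l=1}^d\|\tau_{il}U-U\|^2\Bigr)^{1/2}.
\]
The estimated support $\widehat S$ consists of the $s$ indices with the largest $Z_i(T)$.

\section{Asymptotic theory}

Throughout, $k\ge2$ is fixed and $d\to\infty$, while $\lambda$, $n$ and $1\le s\le d/4$ may depend on $d$. A \emph{sparse spike} is uniform among the vectors in $\R^d$ with exactly $s$ nonzero entries, each equal to $\pm s^{-1/2}$. Its support is $S$. We consider three models with signal strength $\lambda$.
\begin{itemize}
\item \textbf{Model A} (tensor PCA). Here $X=\lambda x^{\otimes k}$ with $x$ uniform on the unit sphere, and $N=d^k$. Put $m=\sqrt d$ and $\lambda_*=m^{k/2}$.
\item \textbf{Model B} (sparse tensor PCA). Here $X=\lambda x^{\otimes k}$ with $x$ a sparse spike, and $N=d^k$. Put $m=\min(s,\sqrt d)$ and $\lambda_*=m^{k/2}$. The case $k=2$ is the sparse spiked Wigner model.
\item \textbf{Model C} (sparse spiked covariance). Here $X=\lambda gx^\top$ with $x$ a sparse spike and $g\sim N(0,I_n)$ independent of it, and $N=nd$. Given $x$, the rows of $X+W$ are $n$ independent samples from $N(0,I_d+\lambda^2xx^\top)$. Put $k=2$, $m=\min(s,\sqrt d)$ and $\lambda_*=(m^2/n)^{1/4}$.
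\end{itemize}
Symmetrizing the noise in Models A and B gives equivalent problems, because the discarded component is independent noise that can be regenerated. In each model, $\lambda_*$ is the usual conjectured computational threshold, up to logarithms.

The loss of an estimator is $1-\langle\widehat x,x\rangle^2$ in Model A, where $\widehat x$ is a unit vector. In Models B and C it is $|S\setminus\widehat S|/s$, where $|\widehat S|=s$. An estimator \emph{recovers the spike} if its expected loss tends to zero.

\begin{theorem}[Equivalence of detection and recovery]\label{thm:main}
Consider Model A, B or C and fix $\delta\in(0,1]$. Let $1\le J\le\log d$ be an integer and put
\begin{equation}\label{eq:L}
L=N^{1/J}(\log d)^{k+2}.
\end{equation}
In Model C assume that $L\lambda\le1$. If $F$ has advantage at least $\delta$ at strength $\lambda$, then an algorithm using $N^{O(J)}$ operations and calls to $F$ recovers the spike at strength $L\lambda$.

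Conversely, two calls to an estimator that recovers the spike at strength $\lambda$ give a test with advantage at least $1/2-o(1)$ at strength $\sqrt2\lambda$.
\end{theorem}

Suppose that $N$ is polynomial in $d$, which restricts only Model C. A large constant $J$ gives $L\le d^\varepsilon$ with polynomial overhead. The polynomial-time thresholds for detection and recovery therefore have the same exponent, whatever that exponent is. The choice $J=\lfloor\log d\rfloor$ gives a polylogarithmic loss with overhead $\exp(O(\log^2d))$, so the equivalence also holds along the subexponential tradeoff between time and signal strength. In Model C, the condition $L\lambda\le1$ allows every spike variance $\lambda^2\le d^{-c}$ with $c>0$ fixed.

Theorem~\ref{thm:general} also applies to tests whose advantage tends to zero. This gives an analogue of the optimal planted clique advantage of Nagda and Raghavendra (2025). They assume hardness of testing, whereas we assume only hardness of recovery.

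\begin{theorem}[Optimal advantage]\label{thm:optimal}
Consider Model A with $k$ even or Model B with $k=2$, and let $1\le\lambda=o(\lambda_*)$. Suppose that, for some $\varepsilon>0$, no polynomial-time algorithm recovers the spike at strength $d^\varepsilon\lambda$ along an infinite sequence of dimensions. Then every polynomial-time test at strength $\lambda$ satisfies
\[
\Adv(F)\le(1+o(1))\,\|\E X\|/\sqrt{2\pi}.
\]
The test $\mathbf 1\{\langle\E X,Y\rangle>0\}$ attains this bound.
\end{theorem}

For the sparse spiked Wigner model, this test is the sign of the trace, and the optimal advantage is $(1+o(1))\lambda/\sqrt{2\pi d}$. We next start from a weak estimator in place of a test.

\begin{theorem}[From weak to consistent estimation]\label{thm:weak}
Consider Model A with $\lambda\ge1$, and fix $\gamma,\delta,\varepsilon>0$. Suppose that a polynomial-time estimator at strength $\lambda$ satisfies $|\langle\widehat x,x\rangle|\ge d^{-1/4+\gamma}$ with probability at least $\delta$. Then a polynomial-time algorithm recovers the spike at strength $d^\varepsilon\lambda$.
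\end{theorem}

For odd $k$, contracting $k-1$ indices of the data in pairs gives $\lambda x+N(0,d^{(k-1)/2}I_d)$. At $\lambda=d^{k/4-\gamma}$ with $0<\gamma<1/4$, the normalized vector has overlap of order $d^{-1/4-\gamma}$. For odd $k$, the exponent $1/4$ thus cannot be improved unless tensor PCA is solvable in polynomial time polynomially below $\lambda_*$.

\section{Conclusion}

A test that outperforms the low-order cumulants of the prior carries information about the signal in the derivatives of its power function. One slightly stronger observation suffices to read this information, and in symmetric models it identifies the spike. This is consistent with the apparent detection--recovery gap for planted submatrices, where detection is already explained by the first cumulant. Our argument does not give a constant-factor loss in polynomial time, and it does not cover covariance spikes larger than the noise.

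\appendix

\section{Proof of Theorem~\ref{thm:general}}

\emph{Step 1: $a_1(t)$ is large at some grid point.} Let $\varphi(t)=\E G(tX)$. Its derivative is
\[
\dot\varphi(t)=\E\langle X,\nabla q_t(tX)\rangle+\E\langle X,\nabla h_t(tX)\rangle .
\]
By \eqref{eq:expansion} and the definition of $q_t$, the first term equals $\sum_{l=1}^Jt^{l-1}\langle\kappa_l,\beta_l(t)\rangle/(l-1)!$. By \eqref{eq:bessel}, its absolute value is at most
\[
\psi(t)=\frac{\|\kappa_1\|}{\sqrt{2\pi}}+\sum_{l=2}^Jl\,t^{l-1}\frac{\|\kappa_l\|}{\sqrt{l!}} .
\]
The function $\psi$ is nondecreasing and $\int_0^1\psi=\Delta_J$. Applying Cauchy--Schwarz to the second term gives
\begin{equation}\label{eq:slope}
|\dot\varphi(t)|\le\psi(t)+\Lambda a_1(t).
\end{equation}
Since $\int_0^1|\dot\varphi|\ge\Adv(F)$, some $t_0$ satisfies $|\dot\varphi(t_0)|-\psi(t_0)>3\Lambda r^J$. Round $t_0$ down to a multiple $t$ of $r^J/\Lambda$. We have $|\ddot\varphi|\le\Lambda^2$ by \eqref{eq:bessel}, so $|\dot\varphi(t)|-\psi(t)>2\Lambda r^J$. By \eqref{eq:slope}, $a_1(t)>2r^J$.

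\emph{Step 2: higher derivatives at a near-maximal pair.} Let $a^*$ be the maximum of $r^ja_j(t)$ over the pairs of Section~\ref{sec:method}. Step 1 gives $a^*>2r^{J+1}$. Fix a near-maximal pair $(t,j)$ and write $a_l=a_l(t)$.

For $l\le J$ we have $r^la_l\le a^*$ by definition. For $l>J$ we have $\nabla^lh_t=\nabla^lG$, so $a_l\le1$ by \eqref{eq:bessel}, and $r^la_l\le r^{J+1}\le a^*$. Since $a^*\le2r^ja_j$, we obtain
\begin{equation}\label{eq:growth}
a_j\ge r^J,\qquad a_{j+i}\le2r^{-i}a_j\quad\text{for all }i\ge1 .
\end{equation}
In particular $t>0$, because $a_j(0)=0$.

\emph{Step 3: parts 1 and 2.} The definition of $q_t$ gives $\E b(X)=0$, and $\E\|b(X)\|^2=j!\,a_j^2\ge r^{2J}$. By construction, $\E f(z+\sigma W)=h_t(z)$ and $\sigma Y=tX+\sigma W$. Apply \eqref{eq:parseval} to each entry of $\nabla^jf$, conditionally on $X$. Using \eqref{eq:growth} and $\binom{j+i}{i}\le(j+1)^i\le(2J)^i$, we get
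\[
\E\|T_0(Y)-b(X)\|^2=j!\sum_{i\ge1}\sigma^{2i}\binom{j+i}{i}a_{j+i}^2
\le4\,j!\,a_j^2\sum_{i\ge1}\Bigl(\frac{2J}{r^2L^2}\Bigr)^i\le\frac{\eta^2}4\,j!\,a_j^2,
\]
because $2J/(rL)^2=\eta^2/32$. Similarly,
\[
\E\|\nabla b(X)\|^2=t^2(j+1)!\,a_{j+1}^2\le8Jr^{-2}j!\,a_j^2\le\eta^2L^2\,j!\,a_j^2 .
\]
If $F$ and the prior are invariant under $O$, then so is $G$, and $q_t\circ O$ satisfies the conditions that define $q_t$. By uniqueness, $q_t$ is invariant. Hence $h_t$ is invariant, which proves part 2.

\emph{Step 4: part 3.} For $l\le J$ and $t$ in the grid, the entries of $\mu_l$ and of $\beta_l(t)=\E[F(tX+W)\He_l(W)]$ are means of random variables with second moments $M^{O(J)}$. There are $M^{O(J)}$ such entries. For any constant $C$, Chebyshev's inequality and a union bound show that $M^{O(J)}$ simulations estimate them all within $M^{-CJ}$, except with probability $1/(2M)$.

Unrolling \eqref{eq:triangular} writes $c_l$ as a sum of at most $2^J$ signed terms. Each term contracts one tensor $\beta$ with tensors $t^i\mu_i/i!$ of total order at most $J$, and $\|\mu_i\|/i!\le(i\Lambda)^i/i!\le(e\Lambda)^i$. The coefficients of $q_t$ and $\widetilde q$ are therefore bounded by $M^{O(J)}$. Errors in the inputs are amplified by at most $M^{O(J)}$, with an exponent that does not depend on $C$. For $C$ large, these errors are negligible at the accuracies required below.

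Next, $j!\,a_j(t)^2$ is the mean inner product of two copies of $F(tX+W)\He_j(W)-\nabla^jq_t(tX)$ that share $X$ and have independent noise. So $M^{O(J)}$ simulations estimate every $a_j(t)$ within $r^{J+1}/2\le a^*/4$, except with probability $1/(2M)$. The pair maximizing the estimate of $r^ja_j(t)$ is then near-maximal.

Finally, by \eqref{eq:parseval},
\[
\nabla^jf(y)=(1-\sigma^2)^{-j/2}\E\bigl[F(y+\sqrt{1-\sigma^2}\,W')\He_j(W')\bigr]-\nabla^j\widetilde q(y),
\]
where $\sigma\le1/8$. Define $T$ by using $M^{O(J)}$ draws of $W'$ and the estimated $\widetilde q$, so that $\E\|T-T_0\|^2\le\eta^2r^{2J}/4$. Part 1 and the triangle inequality finish the proof. \qed

\section{Three lemmas on the spiked models}

The symmetry group is the orthogonal group in Model A, and the group of signed permutations in Models B and C. It acts transitively on the possible spikes.

\begin{lemma}[Decoding]\label{lem:decode}
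Let $x\mapsto B(x)\in\mathcal H$ be nonzero and equivariant under the symmetry group, with $\E B(x)=0$. In Model A assume that $B$ is smooth and $d\ge3$. For every spike $x$ and every $T\in\mathcal H$, the estimator of Section~\ref{sec:method} has loss at most $48K\|T-B(x)\|/\|B(x)\|$.
\end{lemma}

\begin{proof}
Write $B=B(x)$ and $D=T-B$. By transitivity, $\|B\|$ does not depend on $x$.

\emph{Spherical prior.} The orthogonal group is transitive on pairs consisting of a point and a unit tangent vector. Hence there is $\alpha\ge0$ such that the differential of $B$ satisfies $\|dB_x(w)\|^2=\alpha\|w\|^2$ for all $x$ and all $w\perp x$. The Poincar\'e inequality on the sphere has constant $1/(d-1)$, so $\|B\|^2\le\alpha$.

Differentiating the equivariance relation gives $A_{v,i}\cdot B=dB_x(A_{v,i}x)$. For a unit vector $v$,
\[
\sum_iA_{v,i}^\top A_{v,i}=I_d+(d-2)vv^\top\preceq(d-1)I_d .
\]
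The identity gives the first relation below. The inequality, with the triangle inequality over the $K$ slots, gives the second:
\[
Q_B(v)^2=\alpha\bigl(1+(d-2)\langle v,x\rangle^2\bigr),\qquad Q_D(v)\le K\sqrt{d-1}\,\|D\| .
\]
Put $\xi=K\|D\|/\|B\|$. Since $Q_U(v)$ is a seminorm in $U$ and $Q_T(\widehat x)\ge Q_T(x)$, we have $Q_B(\widehat x)\ge(1-2\xi)\sqrt{\alpha(d-1)}$. Thus $1+(d-2)\langle\widehat x,x\rangle^2\ge(1-4\xi)(d-1)$, and the loss is at most $8\xi$.

\emph{Sparse prior.} Say that two spikes differ by a \emph{move} if one is obtained from the other by deleting one nonzero entry and placing an entry of either sign at a position outside the original support. The group is transitive on such pairs. The squared distance between their images under $B$ is therefore a constant $\alpha$. One sign change takes two moves, so spikes that differ in at most two coordinates are joined by at most four moves.

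Reveal the $s$ signed positions of $x$ one at a time, in random order. Given the past, any two values of the next signed position are related by a signed transposition or a sign change that fixes the past. This map couples the two conditional laws so that the spikes differ in at most two coordinates. Each increment of the Doob martingale of $B(x)$ thus has norm at most $4\sqrt\alpha$. By orthogonality of the increments,
\begin{equation}\label{eq:sparsevar}
\|B\|^2\le16s\alpha .
\end{equation}

For $i\in S$ we have $Z_i(B)^2\ge(1-s/d)\alpha\ge3\alpha/4$. For $i\notin S$ we have $Z_i(B)^2=s\alpha/d\le\alpha/4$. The two groups of scores $Z_i(B)$ are thus separated by at least $\sqrt\alpha/3$.

Let $w_i$ be the sum of squares of the entries of $D$ whose first $K$ indices include $i$. Then $\sum_iw_i\le K\|D\|^2$ and $\|\tau_{il}D-D\|^2\le4(w_i+w_l)$. Hence $\sum_iZ_i(D)^2\le8K\|D\|^2$.

Match the elements $i\in S\setminus\widehat S$ with the elements $l\in\widehat S\setminus S$. Each matched pair has $Z_l(T)\ge Z_i(T)$. Since the scores are seminorms, this forces $Z_i(D)+Z_l(D)\ge\sqrt\alpha/3$, and so $Z_i(D)^2+Z_l(D)^2\ge\alpha/18$. Summing over pairs and using \eqref{eq:sparsevar},
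\[
\frac{|S\setminus\widehat S|}{s}\le\frac{144K\|D\|^2}{s\alpha}\le\frac{48^2K\|D\|^2}{\|B\|^2}.
\]
The loss lies in $[0,1]$, so it is at most its square root. This gives the claim.
\end{proof}

\begin{lemma}[Cumulants]\label{lem:cumulants}
Put $\omega=J(kJ)^{k/2}\lambda/\lambda_*$. In all three models, $\|\kappa_l\|\le\omega^l$ for $1\le l\le J$. In Model B with $k=2$, we also have $\|\kappa_1\|=\lambda/\sqrt d$ and $\|\kappa_l\|\le C_l\|\kappa_1\|(\lambda/\lambda_*)^{l-1}$, where $C_l$ depends only on $l$.
\end{lemma}

\begin{proof}
The overlap $R=\langle x,x'\rangle$ has a symmetric law. On the sphere, $\E R^{2p}\le(2p/d)^p$.

For sparse spikes, let $V$ be the size of the intersection of the two supports. Given $V$, the variable $sR$ is a sum of $V$ independent signs, so $\E R^{2p}\le(2p/s^2)^p\E V^p$. The $i$th factorial moment of $V$ is at most $\nu^i$, where $\nu=s^2/d$. The number of partitions of $p$ points into $i$ blocks is at most $\binom pi p^{p-i}$. Hence
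\[
\E V^p\le(\nu+p)^p-p^p\le\min\{(\nu+p)^p,\ p\nu(\nu+p)^{p-1}\}.
\]
Since $(\nu+p)/s^2\le2p/m^2$, both priors satisfy $0\le\E R^u\le(u/m)^u$ for all integers $u\ge1$. The sparse prior also satisfies
\begin{equation}\label{eq:refined}
\E R^{2p}\le C_p\,d^{-1}m^{-2(p-1)} .
\end{equation}

Now $\|\mu_l\|^2=\E\langle X,X'\rangle^l$. In Models A and B this equals $\lambda^{2l}\E R^{kl}$. In Model C it equals $\lambda^{2l}\E\langle g,g'\rangle^l\E R^l$, and $0\le\E\langle g,g'\rangle^l\le(l\sqrt n)^l$. In every case,
\[
\|\mu_l\|\le\bigl((kl)^{k/2}\lambda/\lambda_*\bigr)^l .
\]
The first claim follows from \eqref{eq:cumulant} and $\sum_\pi(|\pi|-1)!\le l^l$.

In Model B with $k=2$ we have $\kappa_1=\lambda I_d/d$ and $\lambda_*=m$. By \eqref{eq:refined}, $\|\mu_l\|\le C_l\|\kappa_1\|(\lambda/m)^{l-1}$. Since $\|\kappa_1\|\le\lambda/m$, every product in \eqref{eq:cumulant} obeys a bound of the same form.
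\end{proof}

The last lemma records the standard spectral and thresholding guarantees [Montanari and Richard (2014); Johnstone and Lu (2009)].

\begin{lemma}[Recovery above $\lambda_*$]\label{lem:easy}
Suppose that $\lambda\ge\lambda_*\log d$, and that $\lambda\le1$ in Model C. Then a polynomial-time algorithm recovers the spike.
\end{lemma}

\begin{proof}
We use the following bound [Vershynin (2018), Theorem 4.6.1]: a $d\times p$ standard Gaussian matrix $W$ with $p\ge d$ satisfies $\|WW^\top-pI_d\|_{\mathrm{op}}=O(\sqrt{pd})$ with probability $1-o(1)$. The estimates below also hold with probability $1-o(1)$. In Model C, the hypotheses give $n\ge m^2\log^4d$.

Suppose first that $m=\sqrt d$. In Models A and B, unfold the data into a $d\times d^{k-1}$ matrix $Y$. Then $YY^\top-d^{k-1}I_d$ differs from $\lambda^2xx^\top$ by $O(\lambda\sqrt d+d^{k/2})=o(\lambda^2)$ in operator norm. In Model C, the sample covariance differs from $I_d+\lambda^2xx^\top$ by $O(\sqrt{d/n})=o(\lambda^2)$. In each case the leading eigenvector is within $o(1)$ of $\pm x$. In the sparse models, take its $s$ coordinates of largest magnitude. Each missed index, matched with a wrongly selected one, contributes at least $1/(2s)$ to the squared error, so the loss is $o(1)$.

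Suppose now that $m=s<\sqrt d$. In Model B, the diagonal entries on the support have means of magnitude $\lambda s^{-k/2}\ge\log d$, while the diagonal noise is uniformly $O(\sqrt{\log d})$. In Model C, the coordinate variances on the support exceed the others by $\lambda^2/s$, while their estimation errors are uniformly $O(\sqrt{(\log d)/n})=o(\lambda^2/s)$. Selecting the $s$ largest magnitudes recovers $S$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}--\ref{thm:weak}}

All three theorems follow from one reduction.

\begin{lemma}[Reduction]\label{lem:reduction}
In Model A, B or C, let $1\le J\le\log d$ and let $L$ be given by \eqref{eq:L}, with $L\lambda\le1$ in Model C. Suppose that Assumption~\ref{ass:moment} holds with $\Lambda\le\sqrt N$, and that $\Adv(F)>\Delta_J+3\Lambda/N$. Then $N^{O(J)}$ operations and calls to $F$ suffice to recover the spike at strength $L\lambda$.
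\end{lemma}

\begin{proof}
Apply a uniformly random element of the symmetry group to the input before each call to $F$. In Model C the group acts on columns. This makes $F$ invariant and preserves its advantage.

Apply Theorem~\ref{thm:general} with $r=N^{-1/J}$ and $\eta=8\sqrt J/(\log d)^{k+2}$. These choices give the value of $L$ in \eqref{eq:L}, and $M=N^{O(1)}$. Condition on the success of the procedure in part 3, and take $d$ large enough that $\eta\le1/2$.

In Models A and B, put $B(x)=b(\lambda x^{\otimes k})$ and $K=kj$. In Model C, put $B(x)=\E_g\,b(\lambda gx^\top)$ and $K=j$. In each case $B$ is equivariant and has mean zero. In Model C, the Gaussian Poincar\'e inequality in $g$ gives
\[
\E\|b(X)-B(x)\|^2\le\lambda^2\E\|\nabla b(X)\|^2\le(\eta L\lambda)^2\E\|b(X)\|^2\le\eta^2\E\|b(X)\|^2 .
\]
In Models A and B the left side is zero. Thus in all three models $\|B\|^2\ge(1-\eta^2)\E\|b(X)\|^2>0$, and
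\[
\bigl(\E\|T-B(x)\|^2\bigr)^{1/2}\le2\eta\bigl(\E\|b(X)\|^2\bigr)^{1/2}\le3\eta\|B\| .
\]
By Lemma~\ref{lem:decode}, the expected loss is at most $144kJ\eta+1/M=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega$ be as in Lemma~\ref{lem:cumulants}. If $\omega>\delta/4$, then for large $d$,
\[
L\lambda\ge\tfrac14\delta k^{-k/2}(\log d)^{k/2+1}\lambda_*\ge\lambda_*\log d,
\]
and Lemma~\ref{lem:easy} applies.

Otherwise $\Delta_J\le\omega/(1-\omega)\le\delta/3$. Assumption~\ref{ass:moment} holds with $\Lambda=\sqrt N$. Indeed, in Models A and B we have $\|X\|=\lambda\le\lambda_*\le\sqrt N$. In Model C we have $\|X\|\le\|g\|$ and $(\E\|g\|^p)^{1/p}\le\sqrt{n+p-2}\le p\sqrt n/2$ for even $p$. For large $d$, $\delta>\delta/3+3N^{-1/2}$, so Lemma~\ref{lem:reduction} applies.

For the converse, split the observation as in \eqref{eq:split}. Run the estimator on each copy, applying an independent random symmetry beforehand and undoing it afterwards. Reject $H_0$ if $\langle\widehat x_+,\widehat x_-\rangle^2\ge1/2$ in Model A, or if $|\widehat S_+\cap\widehat S_-|\ge s/2$ in Models B and C. Under $H_1$ this happens with probability $1-o(1)$. Under $H_0$ the two outputs are independent and uniform. Markov's inequality then bounds the rejection probability by $2/d$ in Model A, and by $2s/d\le1/2$ in Models B and C.
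\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Fix an integer $J>k/\varepsilon$, so that $L\le d^\varepsilon$ for large $d$, and take $\Lambda=\lambda$. Since $k$ is even and $\E R^2=1/d$, Jensen's inequality gives $\|\kappa_1\|^2=\lambda^2\E R^k\ge\lambda^2d^{-k/2}$. Hence $\Lambda/N=o(\|\kappa_1\|)$.

By Lemma~\ref{lem:cumulants}, $\sum_{l=2}^J\|\kappa_l\|=O(\|\kappa_1\|\lambda/\lambda_*)=o(\|\kappa_1\|)$ in both models. Therefore
\[
\Delta_J+3\Lambda/N=(1+o(1))\|\kappa_1\|/\sqrt{2\pi}.
\]
If a polynomial-time test exceeded this by a constant factor in infinitely many dimensions, Lemma~\ref{lem:reduction} would recover the spike in those dimensions, contrary to the hypothesis.

The tensor $\E X$ is invariant and the group is transitive on spikes, so $\langle\E X,X\rangle=\|\E X\|^2$ for every spike. The linear test thus has advantage $\Phi(\|\E X\|)-1/2$, where $\Phi$ is the standard normal distribution function. This attains the bound because $\|\E X\|\le\omega=o(1)$.
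\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Put $\theta=\lambda/\lambda_*$. If $\theta\ge d^{-\varepsilon/2}$, apply Lemma~\ref{lem:easy}. Otherwise, split an observation of strength $\sqrt2\lambda$ as in \eqref{eq:split}, compute $\widehat x$ from $Y_+$, and put $\zeta=\langle Y_-,\widehat x^{\otimes k}\rangle$.

Under $H_0$, $\zeta$ is standard normal. Under $H_1$, given $x$ and $\widehat x$, it is normal with variance one and mean $\lambda\langle\widehat x,x\rangle^k$. With probability at least $\delta$, this mean has magnitude at least $\theta d^{k\gamma}$. Fix an integer $J>k/\varepsilon$ and take $\Lambda=\sqrt2\lambda$. Below, $c>0$ is an absolute constant.

For even $k$ the mean is nonnegative. The test $\mathbf 1\{\zeta>0\}$ then has advantage at least $c\delta\min(1,\theta d^{k\gamma})$, while $\Delta_J+3\Lambda/N=O(\theta)$.

For odd $k$, the test $\mathbf 1\{|\zeta|>1\}$ has advantage at least $c\delta\min(1,\theta^2d^{2k\gamma})$. Here $\kappa_1=0$ and $\lambda\ge1$, so $\Delta_J+3\Lambda/N=O(\theta^2)$.

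Since $\theta\to0$, Lemma~\ref{lem:reduction} applies in both cases for large $d$. It recovers the spike in polynomial time at strength $\sqrt2L\lambda\le d^\varepsilon\lambda$.
\end{proof}

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

Alon, N., Andoni, A., Kaufman, T., Matulef, K., Rubinfeld, R., \& Xie, N. (2007). Testing $k$-wise and almost $k$-wise independence. \emph{STOC}.

Applebaum, B. (2013). Pseudorandom generators with long stretch and low locality from random local one-way functions. \emph{SIAM Journal on Computing}, 42.

Balasubramanian, K., \& Kasiviswanathan, S. (2026). A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.

Barbour, A. D. (1986). Asymptotic expansions based on smooth functions in the central limit theorem. \emph{Probability Theory and Related Fields}, 72.

Berthet, Q., \& Rigollet, P. (2013). Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}.

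Bogdanov, A., Rosen, A., \& Tan, K. Z. (2025). Sample efficient search to decision for $k$LIN. \emph{CRYPTO}.

Brennan, M., \& Bresler, G. (2020). Reducibility and statistical-computational gaps from secret leakage. arXiv:2005.08099.

Brennan, M., Bresler, G., \& Huleihel, W. (2018). Reducibility and computational lower bounds for problems with planted sparse structure. arXiv:1806.07508.

Bresler, G., \& Harbuzova, A. (2026). Average-case reductions for $k$-XOR and tensor PCA. arXiv:2601.19016.

Ding, Y., Kunisky, D., Wein, A. S., \& Bandeira, A. S. (2024). Subexponential-time algorithms for sparse PCA. \emph{Foundations of Computational Mathematics}, 24.

Hirahara, S., \& Shimizu, N. (2024). Planted clique conjectures are equivalent. \emph{STOC}.

Hopkins, S. B., Kothari, P. K., Potechin, A., Raghavendra, P., Schramm, T., \& Steurer, D. (2017). The power of sum-of-squares for detecting hidden structures. arXiv:1710.05017.

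Johnstone, I. M., \& Lu, A. Y. (2009). On consistency and sparsity for principal components analysis in high dimensions. \emph{Journal of the American Statistical Association}, 104.

Kunisky, D., Wein, A. S., \& Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636.

Li, S., \& Zadik, I. (2026). Functional inequalities from the fundamental limits of Bayesian estimation. arXiv:2611.05831.

Montanari, A., \& Richard, E. (2014). A statistical model for tensor PCA. \emph{NeurIPS}.

Nagda, A., \& Raghavendra, P. (2025). On optimal distinguishers for planted clique. arXiv:2505.01990.

Nagda, A., \& Wein, A. S. (2026). From weak to strong testing in Gaussian models. arXiv:2609.36050.

Regev, O. (2009). On lattices, learning with errors, random linear codes, and cryptography. \emph{Journal of the ACM}, 56.

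Schramm, T., \& Wein, A. S. (2022). Computational barriers to estimation from low-degree polynomials. \emph{Annals of Statistics}, 50.

Vershynin, R. (2018). \emph{High-dimensional probability}. Cambridge University Press.

Wein, A. S. (2025). Computational complexity of statistics: New insights from low-degree polynomials. arXiv:2506.10748.

Wein, A. S., El Alaoui, A., \& Moore, C. (2019). The Kikuchi hierarchy and tensor PCA. \emph{FOCS}.

\endgroup
\end{document}
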